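\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}

\title[Stiffness, Superrigidity, and Smooth Actions]
{On Stiffness, Superrigidity, and Smooth Actions of Semisimple Lie Groups and Their Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $C^\infty$ form of Zimmer's cocycle superrigidity theorem for
actions of higher rank semisimple Lie groups and their lattices on closed
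manifolds, assuming only that every stationary measure is invariant.
It follows that such an action preserves a smooth volume and a connection,
and is algebraic if it has a dense orbit. Together with the theorem of Nevo
and Zimmer, this shows that a smooth action with a dense orbit can fail to be
algebraic only if some stationary measure has a flag manifold as a factor.
\end{abstract}

\maketitle

\section{Introduction}

The Zimmer program predicts that smooth actions of higher rank semisimple Lie
groups and their lattices are assembled from algebraic ones
\cite{fisher,labourie}. The main evidence is the cocycle superrigidity theorem.
It says that, given an invariant measure, the derivative of the action is a
finite dimensional representation up to a compact error, but only in a
\emph{measurable} framing. Geometric conclusions require a continuous or smooth
framing. Goetze and Spatzier found a H\"older one for multiplicity free volume
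preserving Anosov actions \cite{gs1}, and used it to classify Cartan actions
\cite{gs2}; see also \cite{fl}. This line of work has led to the classification
of Anosov actions of lattices on nilmanifolds under a lifting hypothesis
\cite{brhw1}, of accessible totally partially hyperbolic volume preserving
actions \cite{dsvx}, and recently of all volume preserving Anosov actions of
lattices in higher rank simple groups \cite{lm}. Other results assume closeness
to an algebraic model \cite{fm}, small dimension \cite{bfh}, or real
analyticity \cite{rhw}. Some hypothesis is necessary. Katok and Lewis
\cite{kl} obtained nonalgebraic ergodic volume preserving actions by blowing up
a fixed point of the action of $SL(n,\mathbb Z)$ on the torus.

In this paper we identify the obstruction to a global smooth framing. Following
Furstenberg \cite{f98}, call an action \emph{stiff} if every stationary measure
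of a random walk on the group is invariant. This is a property of the
topological conjugacy class of the action. The Katok--Lewis examples are not
stiff, because the blow-up inserts a projective space. We show that for a stiff
action the superrigidity framing can be chosen $C^\infty$ on the whole manifold,
for the tangent bundle and for every other equivariant vector bundle
(Theorem \ref{smooth}). We assume no hyperbolicity, no invariant volume or
geometric structure, and no bound on the dimension. It follows that a stiff
action with a dense orbit is algebraic, and for lattices the converse holds by
the work of Benoist and Quint (Theorem \ref{alg}). By the theorem of Nevo and
Zimmer, we obtain a dichotomy for \emph{all} smooth actions with a dense orbit
of a higher rank simple group or lattice: either the action is algebraic, or
one of its stationary measures has a flag manifold as a factor
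(Corollary \ref{dichotomy}). We do not describe the actions of the second kind.
In particular, we do not decide whether an ergodic volume preserving action is
always algebraic on an open dense set.

Our first tool is Theorem \ref{holder}, a H\"older superrigidity theorem. It
takes over the role played in \cite{gs1} by Liv\v{s}ic's theorem and the stable
distribution. Stiffness prevents any vector from being contracted on average by
the random walk. Property (T), on the other hand, forces the walk to leave a set
of small measure quickly, in particular the set where the measurable framing is
large. Together these facts show that the framing lies in every $L^p$ space.
The points where it is badly distorted are then too rare to fill even an
exponentially small ball, and this gives control at every point. The passage
from stationary measures to uniform estimates is an idea of Furstenberg and
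Kifer \cite{fk}. The closest earlier result is that of Fisher and Margulis
\cite{fm}, who deduce continuity from measurable superrigidity for cocycles near
a constant one.

The second tool is a pseudodifferential estimate, Lemma \ref{apriori}, which
raises the regularity to $C^\infty$ without using invariant foliations. It is
modeled on the use of average expansion of covectors by DeWitt and Dolgopyat
\cite{dd}; wave front sets enter rigidity theory in a related way in \cite{fks}.
In the directions where there is no expansion we follow the strategy of Zimmer
\cite{z87} and of Brown, Fisher and Hurtado \cite{bfh}, which combines slow
growth with property (T). The last step, from a smooth framing to a homogeneous
structure, is a classical reduction argument, and a version of it for Anosov
actions appears in \cite{lm}.

\section{Stiffness and H\"older Superrigidity}

This section is devoted to Theorem \ref{holder}. We first fix notation and
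recall the three known results on which it rests.

\subsection{Preliminaries}
Throughout, $G$ is the group of real points of a connected, algebraically simply
connected, semisimple $\R$-group, each of whose simple factors has real rank at
least 2. The letter $D$ denotes either $G$ or a lattice in $G$, not necessarily
cocompact. Let $|\gamma|$ be the word length on $D$ for a compact symmetric
generating neighborhood of the identity. A probability measure $\theta$ on $D$
is \emph{admissible} if it is absolutely continuous with respect to Haar
measure, its support generates $D$, and $\int|\gamma|\,d\theta<\infty$. We write
$\theta^n$ for its convolution powers. By the law of large numbers there is a
constant $B$ with $\theta^n\{|\gamma|\le Bn\}\to1$.

Let $D$ act by a $C^\infty$ action on a closed connected manifold $M$. Fix a
Riemannian metric whose volume $\vol$ has total mass one, and let $J(\gamma,x)$
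be the Jacobian. A probability measure $\nu$ on $M$ is \emph{stationary} if
$\int\gamma_*\nu\,d\theta=\nu$. The action is \emph{stiff} if, for some
admissible $\theta$, every stationary measure is $D$-invariant. By an
\emph{ergodic measure} we always mean a $D$-invariant ergodic probability
measure on $M$.

A \emph{$D$-bundle} is a smooth real or complex vector bundle $\E\to M$ with a
smooth lift of the action by fiberwise linear maps. We give it a smooth metric,
so that $\|\gamma v\|\le e^{C|\gamma|}\|v\|$. It has \emph{subexponential
growth} if for every $\eps>0$ we have
$\|\gamma v\|\le C_\eps e^{\eps|\gamma|}\|v\|$ for all $\gamma$ and $v$.

There are finitely many isomorphism classes of complex representations $\pi$ of
$G$ in each dimension. We fix a representative
$V_\pi=\bigoplus_\sigma V_\sigma\otimes\C^{k_\sigma}$ of each, with $\sigma$
running over irreducible representations and with the orthogonal sum metric.
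Then $K_\pi=\prod_\sigma U(k_\sigma)$ is a maximal compact subgroup of the
centralizer of $\pi(G)$. We write $v=v_0+v_1$, where $v_0$ is fixed by $G$ and
$v_1$ lies in the sum of the nontrivial components. The product $M\times V_\pi$
is a $D$-bundle. Hence so is $\Hom(V_\pi,\E)$, with action
$\gamma\cdot\varphi=\gamma\varphi\pi(\gamma)^{-1}$.

We will use the following facts.

\smallskip
\noindent{\bf (T)} \emph{Property (T)} \cite{z84}. If $D$ is a lattice, replace
$\theta$ by $\frac12(\theta+\delta_1)$, which has the same stationary measures.
There are $\lambda<1$ and $C$ such that, in every unitary representation of $D$
without nonzero invariant vectors,
\[ \Big\|\int\gamma\,d\theta\Big\|\le\lambda \qquad\text{and}\qquad
\|v\|\le C\sup_{|\gamma|\le1}\|\gamma v-v\|. \]
In particular, let $\mu$ be ergodic and let $f$ be a measurable function with
$|f(\gamma x)-f(x)|\le C_0$ for $|\gamma|\le1$. Applying the second inequality to
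truncations of $f$, we see that $f\in L^2(\mu)$, with variance bounded in terms
of $C_0$ alone.

\smallskip
\noindent{\bf (F)} \emph{Furstenberg's theorem} \cite{f63},
\cite[Chapter III]{bl}. For each $\pi$ there is $\chi>0$ such that, uniformly in
$v\in V_\pi$,
\[ \theta^n\big\{\gamma:\ \|\pi(\gamma)v\|^2\ge\|v_0\|^2+e^{2\chi n}\|v_1\|^2
\big\}\longrightarrow1 . \]
This applies because, by Borel density, $D$ acts strongly irreducibly and
unboundedly on each nontrivial real irreducible component. Consequently there is
$c>0$ such that for all large $n$
\begin{equation}\label{grow}
\max_{|\gamma|\le n}\|\pi(\gamma)v\|\ge e^{cn}\|v_1\|\qquad(v\in V_\pi).
\end{equation}

\smallskip
\noindent{\bf (Z)} \emph{Cocycle superrigidity} \cite{z84}, in the form of
\cite[Theorems 1.3 and 1.4]{fm}. Let $\E$ be a complex $D$-bundle and $\mu$ an
ergodic measure. There are a representation $\pi$ and a measurable field of
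isomorphisms $\varphi(x):V_\pi\to\E_x$ such that for each $\gamma$ and
$\mu$-almost every $x$,
\[ \gamma\varphi(x)=\varphi(\gamma x)\,\pi(\gamma)\,k(\gamma,x),
\qquad k(\gamma,x)\in K_\pi . \]
We call $\varphi$ a \emph{superrigid frame} of type $\pi$.

\smallskip
The main result of this section removes the measure from (Z).

\begin{thm}\label{holder}
Suppose the action of $D$ on $M$ is stiff, and let $\E$ be a $D$-bundle. Then
there are mutually isomorphic representations $\pi_x:G\to GL(\E_x)$, H\"older
continuous in $x\in M$, such that
\begin{enumerate}
\item[(a)] $\gamma\,\pi_x(g)\,\gamma^{-1}=\pi_{\gamma x}(\gamma g\gamma^{-1})$
for all $\gamma\in D$, $g\in G$ and $x\in M$, and
\item[(b)] the action of $D$ on $\E$ given by
$\gamma*v=\gamma\,\pi_x(\gamma)^{-1}v$, $v\in\E_x$, has subexponential growth.
\end{enumerate}
\end{thm}

\begin{remark}\label{formal}
We record some formal consequences. By (a), $*$ is an action, and $\gamma*$
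intertwines $\pi_x$ with $\pi_{\gamma x}$. Properties (a) and (b) pass to duals
and tensor products. Let $\E=\E_0\oplus\E_1$ be the splitting into
$\pi_x$-fixed vectors and nontrivial components, and let $\Pi$ be the projection
onto $\E_0$. It is a polynomial in the Casimir operator of $\pi_x$, so it is a
H\"older invariant section of $\End\E$. Applying this to $\Hom(V_\pi,\E)$, where
$\pi\cong\pi_x$, we see that intertwiners $V_\pi\to\E_x$ can locally be chosen
continuously. By compactness, (F) and \eqref{grow} hold for the $\pi_x$
uniformly in $x$, up to constant factors. By (b),
\begin{equation}\label{norms}
\|\gamma v\|=\|\pi_x(\gamma)v\|\,e^{o(|\gamma|)}
\qquad\text{uniformly in $x$ and $v\in\E_x$.}
\end{equation}
Thus a vector with bounded $D$-orbit lies in $\E_0$. A continuous equivariant
bundle map is a section of a $\Hom$ bundle whose values have bounded orbits, so
it intertwines the representations $\pi_x$. In particular the $\pi_x$ are unique.
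They therefore commute with complex conjugation when $\E$ is the
complexification of a real bundle, and it suffices to prove the theorem for
complex bundles.
\end{remark}

\subsection{Proof of Theorem \ref{holder}}
The proof has two parts. In the first we show that the frames in (Z) can be
chosen with tails that decay faster than any power, uniformly in the measure.
In the second we use this to place an approximate frame at every point of $M$,
and we pass to the limit. Stiffness is used only in the next lemma.

\begin{lemma}\label{nocontr}
Let $\F$ be a $D$-bundle and $\eps>0$. There is $\kappa>0$ such that for all
large $n$ and all unit vectors $v\in\F$,
\[ \int\log\|\gamma v\|\,d\theta^n\ge-\eps n \qquad\text{and}\qquad
\theta^n\{\gamma:\|\gamma v\|\ge e^{-2\eps n}\}\ge\kappa . \]
\end{lemma}

\begin{proof}
We may assume $\F$ is complex. The function
$\Phi([v])=\int\log(\|\gamma v\|/\|v\|)\,d\theta$ is continuous on the
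projective bundle $\mathbb P(\F)$. Let $\hat\nu$ be a stationary measure on
$\mathbb P(\F)$ which is ergodic for the random walk, and let $\gamma_n$ denote
the walk at time $n$. By the ergodic theorem, $\frac1n\log\|\gamma_nv\|$
converges almost surely to $\int\Phi\,d\hat\nu$. The projection $\nu$ of
$\hat\nu$ to $M$ is stationary. By stiffness it is invariant, so it is an ergodic
measure and has a superrigid frame $\varphi$. For $v\in\F_x$,
\[ \|\gamma_nv\|\ge\|\varphi(\gamma_nx)^{-1}\|^{-1}\,
\|\pi(\gamma_n)\varphi(x)^{-1}v\| . \]
The point $\gamma_nx$ has law $\nu$ for every $n$. Together with (F), this shows
that $\|\gamma_nv\|$ is bounded away from zero in probability. Hence
$\int\Phi\,d\hat\nu\ge0$, and by ergodic decomposition the same holds for every
stationary measure on $\mathbb P(\F)$.

If the first inequality failed for pairs $(n,v)$ with $n\to\infty$, a weak limit
of the measures $\frac1n\sum_{j<n}\theta^j*\delta_{[v]}$ would be stationary with
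$\int\Phi\le-\eps$. This proves the first inequality. It says that
$Z=\frac1n\log\|\gamma v\|+2\eps$ has mean at least $\eps$. Moreover
$Z\le2\eps+C|\gamma|/n$, and these upper bounds are uniformly integrable for the
measures $\theta^n$. Hence $\theta^n\{Z\ge0\}$ is bounded below independently of
$n$ and $v$.
\end{proof}

Given a $D$-bundle $\F$ and an ergodic measure $\mu$, call a measurable function
$f$ on $M$ an \emph{$\F$-height} if for $\mu$-almost every $x$ there is
$v\in\F_x$ with $f(x)=\log\|v\|$ and $f(\gamma x)=\log\|\gamma v\|$ for almost
every $\gamma$.

\begin{lemma}\label{tails}
Consider a family of pairs $(\mu,f)$, where $\mu$ is ergodic and $f$ is an
$\F$-height for $\mu$. Suppose that $\mu\{f>t\}\to0$ as $t\to\infty$, uniformly
over the family. Then for every $p$ there is $C_p$ such that
$\mu\{f>t\}\le C_pe^{-pt}$ for all $t\ge0$ and all pairs in the family.
\end{lemma}

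\begin{proof}
Fix $\eps>0$, and take $\kappa$ from Lemma \ref{nocontr}. Fix $n$ so large that
the lemma applies and $4\lambda^n\le\kappa^2$. Put $A=\{f>t\}$ and
$A'=\{f>t+2\eps n\}$. For almost every $x\in A'$ we have
$\theta^n\{\gamma:\gamma x\in A\}\ge\kappa$. By (T),
\[ \kappa\,\mu(A')\le\int_{A'}\int 1_A(\gamma x)\,d\theta^n\,d\mu
\le\mu(A)\mu(A')+\lambda^n\sqrt{\mu(A)\mu(A')} . \]
There is $t_0$, independent of the pair, such that $\mu(A)\le\kappa/2$ for
$t\ge t_0$. For such $t$ we get
$\mu(A')\le(2\lambda^n/\kappa)^2\mu(A)\le\lambda^n\mu(A)$. So the tails decay
exponentially at the rate $|\log\lambda|/2\eps$, and $\eps$ is arbitrary.
\end{proof}

\begin{lemma}\label{frames}
Let $\E$ be a complex $D$-bundle. For each ergodic measure $\mu$ there is a
superrigid frame $\varphi$ such that for every $p$,
\[ \mu\big\{\max(\|\varphi\|,\|\varphi^{-1}\|)>e^t\big\}\le C_pe^{-pt}
\qquad(t\ge0), \]
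with $C_p$ independent of $\mu$.
\end{lemma}

\begin{proof}
There are finitely many types, so we consider measures of a fixed type $\pi$.
Use Hilbert--Schmidt norms, which are $K_\pi$-invariant. Then $\log\|\varphi\|$
and $\log\|\varphi^{-1}\|$ are heights for $\Hom(V_\pi,\E)$ and $\Hom(\E,V_\pi)$.
By Lemma \ref{tails}, it suffices to choose the frames so that $\|\varphi\|$ and
$\|\varphi^{-1}\|$ are bounded in probability, uniformly in $\mu$.

Start with any superrigid frame $\varphi'$, and let
$\B_\sigma(x)=\varphi'(x)\circ\Hom_G(V_\sigma,V_\pi)$. This is a measurable
invariant subbundle of $\Hom(V_\sigma,\E)$, and it carries a measurable invariant
Hermitian metric. Conversely, choose any invariant metric on each $\B_\sigma$,
and a measurable orthonormal basis $b_{\sigma,1},\dots,b_{\sigma,k_\sigma}$.
These maps are the components of a new superrigid frame $\varphi$.

We now choose the metrics. Let $g_0$ be the metric on $\B_\sigma$ induced from
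$\Hom(V_\sigma,\E)$, and let $d$ be the distance in the symmetric space of
Hermitian metrics on a fiber. Then $d(\gamma g_0,g_0)\le C$ for $|\gamma|\le1$,
with $C$ independent of $\mu$. By (T), $d(g,g_0)\in L^2(\mu)$ for each invariant
metric $g$. By ergodicity the invariant metrics form a finite dimensional
symmetric space, on which $\int d(g,g_0)^2\,d\mu$ is continuous and proper.
Let $g$ be a minimum, and put $S=\exp_g^{-1}(g_0)$. This is an $L^2$ section of
the bundle of $g$-selfadjoint operators, on whose sections $D$ acts unitarily.
If $S'$ is an invariant section, then the metrics $\exp_g(tS')$ are invariant.
So the first variation formula shows that $S$ is orthogonal to $S'$. In
nonpositive curvature $\exp_g^{-1}$ does not increase distances, so
$\|\gamma S-S\|\le C$ for $|\gamma|\le1$. Now (T) gives
\[ \int d(g,g_0)^2\,d\mu=\|S\|^2\le C', \]
with $C'$ independent of $\mu$. Hence, for the resulting frame $\varphi$, the
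Gram matrices of the $b_{\sigma,i}$ and their inverses are uniformly bounded in
probability. In particular so is $\|\varphi\|$.

Suppose that $\|\varphi^{-1}\|$ is not. Then there are $\delta>0$ and measures
$\mu_j$ with frames $\varphi_j$ such that
$\mu_j\{\|\varphi_j^{-1}\|>j\}\ge\delta$. Let $\hat\mu_j$ be the law of
$\varphi_j(x)k$, where $x$ has law $\mu_j$ and $k$ is uniform in $K_\pi$. These
are $D$-invariant probability measures on the total space of $\Hom(V_\pi,\E)$,
and they form a tight family. A weak limit $\hat\mu$ is invariant and gives mass
at least $\delta$ to the noninvertible maps. By the bound on the Gram matrices,
for $\hat\mu$-almost every map $\psi$ and each $\sigma$, the components
$b_{\sigma,i}$ of $\psi$ are linearly independent.

Take an ergodic component of $\hat\mu$, and let $\varphi''$ be a superrigid frame
of $\E$ for its projection to $M$. If the map $\varphi''(x)^{-1}\psi$ were not
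$G$-equivariant, then by (F) the norm of $\gamma_n\cdot\psi$ would tend to
infinity in probability along the random walk. This contradicts invariance. So
$\varphi''(x)^{-1}\psi$ is almost surely $G$-equivariant. As its components are
independent, it is injective by Schur's lemma. Thus $\hat\mu$-almost every
$\psi$ is invertible, which is a contradiction.
\end{proof}

Next we compare invariant measures with volume.

\begin{lemma}\label{volume}
There is a $D$-invariant measure $\mu_0$ on $M$, of mass at most one, such that
$\vol=F\mu_0$ with $F\in L^2(\mu_0)$.
\end{lemma}

\begin{proof}
Let $Z\subset M$ be an invariant set of positive volume. The group $D$ acts
unitarily on $L^2(Z,\vol)$, regarded as a space of half densities. By Jensen's
inequality and Lemma \ref{nocontr} for $\Lambda^{\rm top}TM$,
\[ \int_Z\int J(\gamma,x)^{1/2}\,d\theta^n\,d\vol\ge e^{-\eps n/2}\vol(Z) \]
for every $\eps>0$ and all large $n$. If there were no invariant vector, (T)
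would bound the left side by $\lambda^n\vol(Z)$. So $Z$ carries an absolutely
continuous invariant probability measure. By exhaustion there is an invariant
probability measure $\mu=\rho\vol$ with $\rho>0$ almost everywhere.

We have $\rho(\gamma x)J(\gamma,x)=\rho(x)$. By (T), $\log\rho$ is square
integrable on almost every ergodic component of $\mu$, with uniformly bounded
variance. Let $m(x)$ be its mean on the component of $x$, and put
$f=m-\log\rho$. On each component $f$ is a $\Lambda^{\rm top}TM$-height of mean
zero. By Lemma \ref{tails}, the integrals of $e^{2f}$ over the components are
uniformly bounded. Put $\mu_0=e^{-m}\mu$ and $F=e^f$, so that $\mu_0$ is invariant
and $\vol=F\mu_0$. The mean of $F$ on each component is at least one, so
$\mu_0(M)\le\vol(M)=1$. It follows that $F\in L^2(\mu_0)$.
\end{proof}

We come to the second part of the proof. Fix a complex $D$-bundle $\E$. An
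\emph{$(n,\eps)$-frame} of type $\pi$ at $x$ is an isomorphism
$\varphi:V_\pi\to\E_x$ such that
\[ e^{-\eps n}\|\pi(\gamma)v\|\le\|\gamma\varphi v\|\le e^{\eps n}\|\pi(\gamma)v\|
\qquad\text{for all $v\in V_\pi$ and $|\gamma|\le n$.} \]
In particular $\|\varphi^{\pm1}\|\le e^{\eps n}$. Let $\tau:\E_x\to\E_{x'}$ be
parallel transport along a short geodesic, for a fixed smooth metric connection.
For $|\gamma|\le n$ and unit vectors $w\in\E_x$, we have
$\|\gamma w\|\ge e^{-Cn}$ and
$\big|\|\gamma\tau w\|-\|\gamma w\|\big|\le e^{Cn}d(x,x')$. Hence there is a
constant $N$, depending only on $\E$, such that for each $\eps$ and all large
$n$:
\begin{equation}\label{move}
\text{if $d(x,x')\le e^{-Nn}$, then $\tau$ takes $(n,\eps)$-frames to
$(n,2\eps)$-frames.}
\end{equation}

\begin{lemma}\label{everywhere}
For every $\eps>0$ and all large $n$, there is an $(n,\eps)$-frame at every point
of $M$.
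\end{lemma}

\begin{proof}
Let $U_n$ be the open set of points with no $(n,\eps/2)$-frame. Choose a set
$\Sigma_n\subset D$ of at most $e^{Cn}$ elements such that every $\gamma$ with
$|\gamma|\le n$ has the form $\gamma'\gamma''$ with $|\gamma'|\le1$ and
$\gamma''\in\Sigma_n$. Let $\mu$ be ergodic, and take $\varphi$ from Lemma
\ref{frames}. For large $n$ and almost every $x$, the map $\varphi(x)$ is an
$(n,\eps/2)$-frame provided that $\|\varphi(\gamma x)^{\pm1}\|\le e^{\eps n/4}$
for all $\gamma\in\Sigma_n$. Therefore $\mu(U_n)\le C_pe^{Cn-p\eps n/4}$ for every
$p$. The same bound holds for $\mu_0$ by ergodic decomposition, and
$\vol(U_n)\le\|F\|_{L^2(\mu_0)}\,\mu_0(U_n)^{1/2}$. So $\vol(U_n)$ decays faster
than any exponential. For large $n$, then, $U_n$ contains no ball of radius
$e^{-Nn}$, and \eqref{move} finishes the proof.
\end{proof}

Approximate frames determine the representation up to a small error. Indeed, let
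$\varphi$ and $\varphi'$ be $(n,\eps)$-frames at the same point, of types $\pi$
and $\pi'$, and put $T=\varphi'^{-1}\varphi$. Then
$\|T^{-1}\|\le e^{2\eps n}$ and
$\|\pi'(\gamma)T\pi(\gamma)^{-1}\|\le e^{2\eps n}$ for $|\gamma|\le n$. Apply
\eqref{grow} to $\Hom(V_\pi,V_{\pi'})$, with one constant $c$ for all pairs of
types. We get $T=T_0+T_1$, where $T_0$ is $G$-equivariant and
$\|T_1\|\le Ce^{(2\eps-c)n}$. If $\eps\le c/20$ and $n$ is large, then $T_0$ is
invertible, so $\pi=\pi'$. Moreover, for unit vectors $X\in\mathfrak g$,
\begin{equation}\label{close}
\|\varphi\,d\pi(X)\varphi^{-1}-\varphi'\,d\pi(X)\varphi'^{-1}\|
=\|\varphi'\,[T_1,d\pi(X)]\,\varphi^{-1}\|\le e^{-cn/2}.
\end{equation}

Fix $\eps\le c/80$, and choose $(n,\eps)$-frames $\varphi_n(x)$ by Lemma
\ref{everywhere}. An $(n+1,\eps)$-frame is an $(n,2\eps)$-frame. Hence, for large
$n$, the type of $\varphi_n(x)$ does not depend on $n$. By \eqref{move} it is
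locally constant in $x$, so it is a single representation $\pi$. By
\eqref{close} the limit
\[ d\pi_x=\lim_{n\to\infty}\varphi_n(x)\,d\pi\,\varphi_n(x)^{-1} \]
exists, with error $O(e^{-cn/2})$. The same estimate holds for any choice of
$(n,c/20)$-frames. By \eqref{move}, if $d(x,x')\le e^{-Nn}$ then
$\tau\,d\pi_x\tau^{-1}$ and $d\pi_{x'}$ differ by $O(e^{-cn/2})$. So $d\pi_x$ is
H\"older in $x$. It is a representation of $\mathfrak g$ with the same character
as $d\pi$, and therefore integrates to a representation $\pi_x\cong\pi$ of $G$.

For fixed $\gamma$ and large $n$, the map
$\gamma\varphi_n(x)\pi(\gamma)^{-1}$ is an $(n-|\gamma|,2\eps)$-frame at
$\gamma x$. Passing to the limit gives (a). To prove (b), write $\gamma$ as a
product of $O(|\gamma|)$ exponentials of vectors of norm at most one in
$\mathfrak g$. Since $d\pi_x$ is bounded, any $(n,\eps)$-frame $\varphi$ at $x$
satisfies
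\[ \|\gamma\,\pi_x(\gamma)^{-1}-\gamma\,\varphi\,\pi(\gamma)^{-1}\varphi^{-1}\|
\le e^{C|\gamma|-cn/2}, \]
with $C$ independent of $\eps$. Take $n=k|\gamma|$ for a fixed integer
$k\ge\max(1,2C/c)$. We find $\|\gamma\,\pi_x(\gamma)^{-1}\|\le e^{2\eps k|\gamma|}+1$
for all large $|\gamma|$. As $\eps$ can be taken arbitrarily small, (b) follows.
\qed

\section{Smooth Actions of Semisimple Groups and Their Lattices}

We now improve Theorem \ref{holder} to the $C^\infty$ category and deduce the
classification of stiff actions. The results are stated first, and the two
theorems are proved in the subsections that follow.

\subsection{Statement of Results}
As before, $D$ is $G$ or a lattice in $G$, and it acts smoothly on a closed
connected manifold $M$.

\begin{thm}\label{smooth}
Suppose the action is stiff, and let $\E$ be a real $D$-bundle of rank $d$. Then
there exist
\begin{enumerate}
\item a representation $\pi:G\to GL(d,\R)$,
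\item a compact subgroup $K\subset GL(d,\R)$ commuting with $\pi(G)$, and
\item a $C^\infty$ reduction $P\to M$ of the frame bundle of $\E$ to $K$,
\end{enumerate}
such that $\gamma\,\varphi\,\pi(\gamma)^{-1}\in P$ for all $\gamma\in D$ and
$\varphi\in P$.
\end{thm}

\begin{remark}
In the language of \cite{gs1}, $P$ is a smooth totally $\pi$-simple section of
the frame bundle modulo $K$, defined on all of $M$. In particular the smooth
algebraic hull is contained in $\pi(G)K$. No multiplicity assumption is needed
for $K$ to be compact.
\end{remark}

Let $L$ be a simply connected Lie group, and let $Y$ be a finite disjoint union of
quotients $\Lambda\backslash L$ by cocompact lattices. The left invariant
Maurer--Cartan form descends to a coframe $\Omega$ on $Y$. A diffeomorphism of
$Y$ is \emph{affine} if it multiplies $\Omega$ by a constant automorphism of the
Lie algebra of $L$, called its \emph{linear part}. We call the action of $D$ on
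$M$ \emph{algebraic} if there are such a $Y$ and commuting affine actions on $Y$
of $D$ and of a compact Lie group $K$ with the following properties. The group
$K$ acts freely, the linear part of the $D$ action extends to a representation of
$G$, and $M$ is equivariantly $C^\infty$ diffeomorphic to $Y/K$. Isometric actions
on compact homogeneous spaces, translations of $G$ on compact double coset
manifolds, and the action of $SL(n,\mathbb Z)$ on the $n$-torus are examples.

\begin{thm}\label{alg}
A stiff action preserves a smooth positive density and a smooth affine
connection. If it has a dense orbit, then it is algebraic. Conversely, an
algebraic action of a lattice is stiff for every finitely supported admissible
$\theta$.
\end{thm}

The first corollary makes no assumption on the action.

\begin{cor}\label{dichotomy}
Let $G$ be almost simple. Every smooth action of $D$ on a closed connected
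manifold $M$ has one of the following properties.
\begin{enumerate}
\item It preserves a smooth positive density and a smooth connection, satisfies
the conclusion of Theorem \ref{smooth}, and is algebraic if it has a dense orbit.
\item There are a stationary measure $\nu$ on $M$, a proper parabolic subgroup
$Q\subset G$, and a measurable $D$-equivariant map $(M,\nu)\to G/Q$ which takes
$\nu$ into the smooth measure class.
\end{enumerate}
\end{cor}

\begin{proof}
If $D=G$, let $\theta$ have a continuous compactly supported density which is
positive at the identity. If $D$ is a lattice, let $\theta$ be a Furstenberg
measure, that is, a fully supported measure whose Poisson boundary is the full
flag manifold of $G$ with its rotation invariant measure. It can be chosen with
finite first moment for the Riemannian distance \cite{kai}, and hence for the
word metric \cite{lmr}. If every stationary measure is invariant, then (1) holds
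by Theorems \ref{smooth} and \ref{alg}. Otherwise some ergodic stationary measure
is not invariant. Such a measure has a factor as in (2), by
\cite[Theorem 1]{nz} for $G$ and by \cite[Theorem B]{bh} for lattices.
\end{proof}

A criterion for stiffness in terms of Lyapunov exponents is given in
\cite{brhw2}. The next corollary uses two purely topological criteria.

\begin{cor}
\begin{enumerate}
\item A smooth distal action of $D$ on a closed connected manifold preserves a
smooth Riemannian metric.
\item If a smooth action of a lattice on a closed connected manifold has a dense
orbit and is a continuous factor of an algebraic action, then it is algebraic.
\end{enumerate}
\end{cor}

\begin{proof}
Distal actions are stiff \cite{f98}. Apply Theorem \ref{smooth} to $TM$, and
suppose $\pi$ is nontrivial. By (F) and Oseledets' theorem there are $v\ne0$ and
$\gamma_n\in D$ with $\pi(\gamma_n)v\to0$. Then $\gamma_nw\to0$ for some nonzero
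$w\in T_xM$, which we may take small. The exponential map of the invariant
connection is equivariant, so $x$ and $\exp_xw$ are distinct and proximal. Hence
$\pi$ is trivial, and $P$ defines an invariant metric.

For (2), let $\theta$ be finitely supported. The lifts of a stationary measure to
the algebraic extension form a compact convex set preserved by convolution with
$\theta$, so one of them is stationary. That lift is invariant by Theorem
\ref{alg}. Thus the factor is stiff, and Theorem \ref{alg} applies to it.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
We first prove an estimate for invariant sections which fails only in the
directions, and on the covectors, that are fixed by $G$. We apply it to the
projection $\Pi$, whose variation avoids those directions. We then apply it to an
averaged metric, whose regularity at those covectors comes from property (T).
In this subsection, norms of sections without a subscript are $L^2(\vol)$ norms,
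and $H^b$ is the $L^2$ Sobolev space. We use the standard calculus of
pseudodifferential operators \cite[Section 18.1]{hor}.

Let $\F$ be a $D$-bundle, and fix $b>0$. For $0<h\le1$ and $\zeta\in T^*M$ put
\[ m_h(\zeta)=\langle\zeta\rangle^{b+1/2}\,(1+h\langle\zeta\rangle)^{-1/2},
\qquad \langle\zeta\rangle=(1+\|\zeta\|^2)^{1/2}. \]
Let $E_h$ be the operator on sections of $\F$ obtained by quantizing
$m_h\cdot\mathrm{Id}$ in a fixed finite atlas. Each $E_h$ has order $b$, and the
family is bounded among operators of order $b+\frac12$. A section $s\in H^b$ lies
in $H^{b+1/2}$ if $\|E_hs\|$ stays bounded as $h\to0$.

\begin{lemma}\label{apriori}
Let $s\in H^b$ be a $D$-invariant section of $\F$. Let $A$ be a classical
pseudodifferential operator of order zero on $\F$. Suppose that its principal
symbol $a$ satisfies $\|a(\zeta)w\|\ge\frac12\|w\|$ whenever
$0\ne\zeta\in(T^*M)_0$ and $w\in\F_0$ lie over the same point. Then
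\[ \|E_hs\|\le5\,\|AE_hs\|+C, \]
with $C$ independent of $h$.
\end{lemma}

\begin{proof}
By compactness there is $\delta>0$ such that for all $\zeta\neq0$ and $w$ over the
same point $x$, one of the following holds:
\[ \|a(\zeta)w\|\ge\tfrac14\|w\|,\qquad \|\zeta_1\|\ge\delta\|\zeta\|,\qquad
\|w_1\|\ge\delta\|w\| . \]
Here $\zeta_1$ and $w_1$ are the components in $(T^*M)_1$ and $\F_1$. Let
$\theta'$ be the normalized restriction of $\theta^n$ to $\{|\gamma|\le Bn\}$, and
define a Hermitian symbol $q_h$ by
\[ \langle q_h(\zeta)w,w\rangle=\int J(\gamma,x)\,m_h(\gamma\zeta)^2\,
\|\gamma w\|^2\,d\theta'(\gamma). \]
We claim that, for a suitable $n$, this is at least $3m_h(\zeta)^2\|w\|^2$ in the
second and third cases, for all $h$ and all large $\zeta$.

Put $t=\|\gamma\zeta\|/\|\zeta\|$. For large $\zeta$ we have
$m_h(\gamma\zeta)\ge c_b\min(t^b,t^{b+1/2})\,m_h(\zeta)$, where $c_b>0$ depends
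only on $b$. Let $\eps>0$. By \eqref{norms} and (F), for all large $n$ and
uniformly in $(\zeta,w)$, there is a set of $\gamma$ of $\theta'$-measure at least
$\frac12$ with the following property. The three numbers $J(\gamma,x)$, $t$ and
$\|\gamma w\|/\|w\|$ are at least $e^{-\eps n}$, and one of the last two is at
least $e^{\chi n/2}$. (For $J$, note that $G$ has no nontrivial one dimensional
representation.) Taking $\eps$ small in terms of $b$ and $\chi$, and then $n$
large, proves the claim.

It follows that $q_h+48m_h^2a^*a-3m_h^2\ge0$ for large $\zeta$. These symbols form
a bounded family of order $2b+1$. By the invariance of $s$ and the change of
variables formula for pseudodifferential operators,
\[ \|E_hs\|^2=\int\|E_h\gamma s\|^2\,d\theta'
=\langle\mathrm{Op}(q_h)s,s\rangle+O(\|s\|_{H^b}^2), \]
uniformly in $h$. The sharp G\aa rding inequality for systems \cite{ln} now gives
\[ \|E_hs\|^2+48\|AE_hs\|^2-3\|E_hs\|^2\ge-C\|s\|_{H^b}^2 . \]
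It applies to $s$ because, for fixed $h$, every term is continuous on $H^b$. The
lemma follows.
\end{proof}

\begin{lemma}\label{proj}
For every $D$-bundle $\E$, the projection $\Pi$ onto $\E_0$ is $C^\infty$.
\end{lemma}

\begin{proof}
Since $\Pi$ is H\"older, it lies in $H^b$ for some $b>0$. It suffices to show that
$\Pi\in H^b$ implies $\Pi\in H^{b+1/2}$. Take $\F=\End\E$ and $u=E_h\Pi$. Below,
$C$ is independent of $h$ and $\eta$, and $C_\eta$ is independent of $h$.

Given $0<\eta<\frac12$, write $\Pi=\Pi'+\psi$ with $\Pi'$ smooth and
$\|\psi\|_\infty\le\eta$. From $\Pi^2=\Pi$ we get
\begin{equation}\label{square}
\Pi=\Pi'\Pi+\Pi\Pi'-\Pi'^2+\psi^2 .
\end{equation}
The usual product estimate holds uniformly in $h$:
\begin{equation}\label{moser}
\|E_h(\psi^2)\|\le C\|\psi\|_\infty\big(\|E_h\psi\|+\|\psi\|_{H^b}\big).
\end{equation}
To see this, localize in charts and let $\Delta_j$ be the Littlewood--Paley
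projections. Up to lower order terms, $\|E_h\psi\|^2$ is comparable to
$\sum_jm_h(2^j)^2\|\Delta_j\psi\|^2$. We have
$\|\Delta_j(\psi^2)\|\le C\|\psi\|_\infty\sum_{i\ge j-3}\|\Delta_i\psi\|$, and
$m_h(2^j)\le C2^{-b(i-j)}m_h(2^i)$ for $i\ge j-3$. Since $b>0$, Young's inequality
gives \eqref{moser}.

Apply $E_h$ to \eqref{square}.The commutator of $E_h$ with multiplication by
$\Pi'$ is uniformly bounded from $H^b$ to $L^2$. Therefore
\[ \|\Pi u+u\Pi-u\|\le C\eta\|u\|+C_\eta . \]
Now $\Pi u+u\Pi-u=\Pi u\Pi-(1-\Pi)u(1-\Pi)$. So the two diagonal blocks of $u$,
relative to $\E_0\oplus\E_1$, satisfy a bound of the same form. Let $\Pi^\sharp$
be the projection of $\F$ onto $\F_0$. It annihilates the off-diagonal blocks,
because $\Hom(\E_0,\E_1)$ and $\Hom(\E_1,\E_0)$ contain no nonzero $G$-fixed
vectors. Hence $\|\Pi^\sharp u\|\le C\eta\|u\|+C_\eta$.

Let $A$ be multiplication by a smooth section of $\End\F$ uniformly within $\eta$
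of $\Pi^\sharp$. Lemma \ref{apriori} applies to $s=\Pi$ and yields
\[ \|u\|\le5\|Au\|+C_\eta\le C\eta\|u\|+C_\eta . \]
Fix $\eta$ with $C\eta<1$. As $\|u\|$ is finite for each $h$, it is bounded
independently of $h$.
\end{proof}

Fix a compactly supported admissible measure $\theta_0$ whose support is a
neighborhood of the identity, so that (T) holds for $\theta_0$.

\begin{lemma}\label{metric}
Let $\E$ be a real $D$-bundle of subexponential growth, and let $s_0$ be a smooth
metric on $\E$. Then the metrics $s_n=\int\gamma s_0\,d\theta_0^n$ converge in
$L^2$ to a $C^\infty$, positive definite, $D$-invariant metric $s$.
\end{lemma}

\begin{proof}
The $s_n$ are sections of $\F=\mathrm{Sym}^2\E^*$, which has subexponential
growth. By (F), the superrigid frames of its complexification have trivial type.
Let $\mu$ be ergodic, and take $\varphi$ from Lemma \ref{frames}. In this frame
$D$ acts unitarily on $L^2(\mu)$-sections. By (T),
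\[ \|s_{n+1}-s_n\|_{L^1(\mu)}\le
2\lambda^n\,\|\varphi\|_{L^2(\mu)}\,\|\varphi^{-1}s_0\|_{L^2(\mu)}\le C\lambda^n, \]
with $C$ independent of $\mu$. So the same bound holds in $L^1(\mu_0)$. We also
have $\|s_n\|_\infty\le C_\eps e^{\eps n}$ for every $\eps$. By Lemma \ref{volume}
and the Cauchy--Schwarz inequality, there is $\alpha>0$ with
\begin{equation}\label{cauchy}
\|s_{n+1}-s_n\|\le Ce^{-\alpha n}.
\end{equation}
The same argument bounds $\|\gamma s_n-s_n\|$ for each fixed $\gamma$. Hence $s_n$
converges in $L^2$ to an invariant section $s\ge0$. Since
$\|s_n\|_{H^1}\le e^{Cn}$, interpolation with \eqref{cauchy} shows that $s\in H^b$
for some $b>0$.

By Lemma \ref{proj}, $(TM)_0$ is a smooth invariant subbundle, and it has
subexponential growth. Let $X_1,\dots,X_m$ be smooth vector fields spanning it, and
let $\nabla$ be a smooth connection on $\F$. For a smooth section $\psi$, let
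$[\psi]_k$ be the largest supremum norm of a derivative
$\nabla_{X_{i_1}}\cdots\nabla_{X_{i_k}}\psi$. The image of $X_i$ under
$\gamma^{-1}$ is a combination of the $X_j$ with smooth coefficients of size at
most $C_\eps e^{\eps|\gamma|}$. So the chain rule gives
\[ [\gamma\psi]_k\le C_{k,\eps}\,e^{\eps|\gamma|}[\psi]_k
+C_{k,\gamma}\sum_{j<k}[\psi]_j \]
for every $\eps$, where $C_{k,\gamma}$ is bounded on compact subsets of $D$. Apply
this to the elements of a large fixed ball in $D$, and iterate the resulting
triangular system of inequalities. We obtain
$[s_n]_k\le C_{k,\eps}e^{\eps n}$ for all $k$ and $\eps$. Put
$\psi_n=s_{n+1}-s_n$. Integration by parts gives
\[ \|\nabla_{X_i}^k\psi_n\|^2\le C_k\|\psi_n\|\sum_{j\le2k}[\psi_n]_j , \]
which decays exponentially by \eqref{cauchy}. Thus $\nabla_{X_i}^ks\in L^2$ for all
$i$ and $k$. By microlocal elliptic regularity, the wave front set of $s$ lies in
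the annihilator of $(TM)_0$, which is $(T^*M)_1$.

Choose a scalar operator $A$ of order zero whose principal symbol is one on
$(T^*M)_0$, and which is microlocally zero near $(T^*M)_1$. Then $\|AE_hs\|$ is
bounded in $h$, for every value of $b$. By Lemma \ref{apriori}, $s\in H^b$ implies
$s\in H^{b+1/2}$. So $s$ is $C^\infty$.

Finally, $s_n\ge e^{-\eps n}s_0$ for every $\eps$ and all large $n$. Suppose $s$ is
degenerate at $x$. On the ball of radius $r=e^{-2\eps n}$ about $x$, its least
eigenvalue relative to $s_0$ is $O(r)$. Hence
$\|s-s_n\|\ge C^{-1}e^{-\eps n}r^{(\dim M)/2}$ for large $n$. For small $\eps$ this
contradicts \eqref{cauchy}.
\end{proof}

We can now finish the proof. Let $\E$ be a real $D$-bundle, and let $\pi$ be a
representation on $\R^d$ isomorphic to the $\pi_x$ of Theorem \ref{holder}. The
intertwiners from $\pi$ to $\pi_x$ form the bundle $\Hom(\R^d,\E)_0$. It is smooth
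by Lemma \ref{proj}, and each fiber contains an isomorphism. Hence $\pi_x$ is
smooth in $x$, and $*$ makes $\E$ a $D$-bundle of subexponential growth.

Fix a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Call an
inner product on a representation \emph{compatible} if $\mathfrak k$ acts by skew
and $\mathfrak p$ by symmetric operators. Compatible inner products exist and form
a convex cone. Any two of them differ by a positive operator commuting with $G$.
Using a partition of unity, choose a smooth metric $s_0$ on $\E$ which is
compatible with each $\pi_x$. The maps $\gamma*$ intertwine the $\pi_x$, so they
preserve compatibility. Lemma \ref{metric}, applied to the action $*$, gives a
smooth compatible metric $s$ which is invariant under $*$.

Give $\R^d$ a compatible inner product, and let $K$ be the group of its isometries
that commute with $\pi(G)$. Let $P_x$ be the set of isometries $\R^d\to(\E_x,s)$
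which intertwine $\pi$ with $\pi_x$. Polar decomposition of a smooth local field of
intertwiners gives smooth local sections of $P$. So $P$ is a smooth principal
$K$-bundle. For $\varphi\in P_x$,
\[ \gamma\,\varphi\,\pi(\gamma)^{-1}=\gamma\,\pi_x(\gamma)^{-1}\varphi
=\gamma*\varphi\in P_{\gamma x}. \]
This proves Theorem \ref{smooth}. \qed

\subsection{Proof of Theorem \ref{alg}}
Assume that the action is stiff. Applying Theorem \ref{smooth} to
$\Lambda^{\rm top}TM$, where $\pi$ must be trivial, gives a smooth invariant
positive density. Invariant connections come from the following observation.

\begin{lemma}\label{split}
Every surjective smooth equivariant map $\E\to\E'$ of real $D$-bundles has a smooth
equivariant right inverse.
\end{lemma}

\begin{proof}
By Remark \ref{formal}, the kernel is preserved by the $\pi_x$, and hence by $*$.
Take its orthogonal complement for the metric $s$ constructed above. The complement
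is preserved by $\pi_x$ because $s$ is compatible, and by $*$ because $s$ is
invariant. So it is $D$-invariant.
\end{proof}

Applied to the projection $J^1(TM)\to TM$ from the bundle of 1-jets of vector
fields, the lemma gives a smooth invariant affine connection.

Now suppose there is a dense orbit. Take $\pi$ and $P$ from Theorem \ref{smooth} for
$\E=TM$, and let $D$ act on $P$ by
$\gamma\cdot\varphi=\gamma\varphi\pi(\gamma)^{-1}$. This action commutes with the
structure group. Among the smooth $D$-invariant reductions of $P$ to closed
subgroups, choose one with minimal structure group. Call it $Y$, and from now on let
$K$ denote its structure group. Lemma \ref{split}, applied to $TY/K\to TM$, gives a
$D$-invariant principal connection form $\eta$ on $Y$. The canonical $\R^d$-valued
form $\omega$ on the frame bundle satisfies $\gamma^*\omega=\pi(\gamma)\omega$. Thus
$\Omega=(\omega,\eta)$ is a coframe on $Y$ with values in
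$W=\R^d\oplus\mathrm{Lie}(K)$, and
\[ \gamma^*\Omega=\hat\pi(\gamma)\Omega,\qquad k^*\Omega=k^{-1}\Omega
\qquad(\gamma\in D,\ k\in K), \]
where $\hat\pi$ is the sum of $\pi$ and a trivial representation.

Define the structure function $\mathbf c:Y\to\Lambda^2W^*\otimes W$ by
$d\Omega=-\frac12\mathbf c(\Omega,\Omega)$. It satisfies
$\mathbf c(\gamma y)=\hat\pi(\gamma)\mathbf c(y)$ and
$\mathbf c(yk)=k^{-1}\mathbf c(y)$. Since $Y$ is compact, each $\mathbf c(y)$ has a
bounded $D$-orbit, and so is fixed by $G$ by \eqref{grow}. Hence $\mathbf c$ is
$D$-invariant. As there is a dense orbit in $M$, the image of $\mathbf c$ is a single
$K$-orbit. A level set of $\mathbf c$ is then a smooth invariant reduction of $Y$ to
the stabilizer of a point of that orbit. By minimality, $\mathbf c$ is constant.

The identity $d^2\Omega=0$ now shows that $\mathbf c$ is a Lie bracket on $W$. Let $L$
be the corresponding simply connected group. The vector fields on which $\Omega$ is
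constant are complete, so they generate a locally free right action of $L$ on $Y$ with
open orbits. Each component of $Y$ is therefore a compact quotient
$\Lambda\backslash L$, with Maurer--Cartan form $\Omega$. The displayed identities show
that $D$ and $K$ act affinely, and that the linear part of $D$ extends to $G$. Since
$M=Y/K$, the action is algebraic.

For the converse, let $D$ be a lattice acting algebraically on $M=Y/K$, and let
$\theta$ be finitely supported and admissible. The $K$-invariant lift to $Y$ of a
stationary measure on $M$ is stationary. The Lie group $D\ltimes L$ acts on $Y$ with
finitely many orbits, and each is a quotient of $D\ltimes L$ by a cocompact lattice.
The adjoint action of $D$ is the restriction of a representation of $G$. So its
Zariski closure is Zariski connected and semisimple without compact factors. Under
these hypotheses, Benoist and Quint \cite[Theorem 1.1]{bq} show that every ergodic
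stationary measure is invariant. Hence the action on $M$ is stiff. \qed

\end{document}
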